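\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ha}{\mathcal{H}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Fav}{Fav}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Analytic capacity and the decay of Favard length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast the projections of a non-removable planar set can shrink. For a nondecreasing function $\psi$, the condition $\Fav(E(\delta))\leq\psi(\delta)$ on the Favard length of the $\delta$-neighbourhoods of $E$ forces $E$ to be removable for bounded analytic functions if and only if $\int_0\psi(\delta)^{-2}\log^{-3}(1/\delta)\,d\delta/\delta=\infty$. We also show that a non-removable set can have zero $\alpha$-Crofton length for every $\alpha<1$, which completes a theorem proved by Murai for $\alpha<1/2$.
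\end{abstract}

\maketitle

\section{Introduction}
The analytic capacity of a compact set $E\subset\C$ is
$$\gamma(E)=\sup|f'(\infty)|,$$
where $f$ runs over the analytic functions on $\C\setminus E$ with $|f|\leq1$. It vanishes exactly when $E$ is removable for bounded analytic functions. In 1967 Vitushkin \cite{V} conjectured that this happens if and only if the Favard length
$$\Fav(E)=\int_0^\pi|\pi_\theta(E)|\,d\theta$$
is zero. Here $\pi_\theta(z)=\re(e^{-i\theta}z)$ and $|\cdot|$ is Lebesgue measure on the line.

For sets of finite length the conjecture is true, by the work of Calder\'on \cite{C} and David \cite{D}. Mattila showed in \cite{M1} that it fails in general, and Jones and Murai \cite{JM} then found a non-removable set of zero Favard length. Joyce and M\"orters \cite{JoM} gave a simpler example, using curvature of measures. Recently Chang, D\k{a}browski and Del Nin \cite{CDD} obtained further examples among random Cantor sets, for which they also found sharp estimates of the decay of Favard length. The other implication, from $\Fav(E)>0$ to $\gamma(E)>0$, remains open, see \cite{CT} and \cite{Da}, and we do not address it.

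These examples raise the problem of finding what smallness of the projections does force removability. One way to measure it is through the $\delta$-neighbourhoods $E(\delta)$. Mattila's energy method \cite{M2}, applied to a Frostman measure, gives
\begin{equation}\label{old}
\gamma(E)\leq C\log(1/\delta)\,\Fav(E(\delta)),\qquad 0<\delta\leq1/2,
\end{equation}
when $\diam(E)\leq1$. A second way is to count the points in which a line meets the boundary of a cover of $E$. Integrating this number over all lines gives length, which controls $\gamma$ by Painlev\'e's theorem. Integrating its $\alpha$-th power gives the $\alpha$-Crofton length $\Cr_\alpha$. Murai proved in \cite{Mu} that for $0<\alpha<1/2$ there are non-removable sets with $\Cr_\alpha(E)=0$. To our knowledge neither the critical rate of decay nor the range $1/2\leq\alpha<1$ had been settled.

We settle both. In Theorem \ref{main} we strengthen (\ref{old}) to
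$$\gamma(E)\leq C\left(\int_0^{1/2}\frac{d\delta}{\delta\,\log^3(1/\delta)\,\Fav(E(\delta))^2}\right)^{-1/2}.$$
In Theorem \ref{sharp} we show that every rate for which this integral converges is allowed for a non-removable set, even in all directions at once. For instance, the bound
$$\Fav(E(\delta))\leq C\,\frac{(\log\log(1/\delta))^{a}}{\log(1/\delta)}\qquad\text{for small }\delta$$
forces $E$ to be removable if and only if $a\leq1/2$. In Theorem \ref{murai} we extend Murai's theorem to all $\alpha<1$, and in fact to every sublinear function of the number of intersections.

For the upper bound we split the scales into the blocks $2^{-2^{k+1}}<r\leq2^{-2^k}$. We show that, throughout a block, a measure of finite curvature has little mass transversal to a single local direction, with errors that are square summable in $k$. The tool is an exact symmetrization formula for one coordinate of a regularized Cauchy kernel. It is a variant of Melnikov's identity \cite{Me} and of its one-coordinate form, due to Mateu, Prat and Tolsa \cite{MPT}. The use of mass in cones to study projections is familiar from \cite{MO} and \cite{CT}. Our examples are Cantor sets whose direction turns slowly. This mechanism is due to Joyce and M\"orters \cite{JoM} and to Hrycak, see \cite[Appendix]{A}. We implement it with only two children per step, so that a full turn in $2m$ steps gains a factor $m$ in every projection, uses $O(m)$ dyadic scales, and costs an amount of curvature independent of $m$.

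Section \ref{sec:not} fixes the notation and states the results that we quote. Section \ref{sec:upper} contains the upper bound for analytic capacity. In Section \ref{sec:cantor} we construct the examples and obtain the integral test, and in Section \ref{sec:crofton} we treat Crofton length.

\section{Notation and Setting}\label{sec:not}
We identify $\C$ with $\R^2$ and write $z\cdot w$ for the scalar product. The disc $B(z,r)$ and the neighbourhood $E(\delta)=\{z:\dist(z,E)\leq\delta\}$ are closed. We write $a\lesssim b$ if $a\leq Cb$ for an absolute constant $C$, and $a\approx b$ if $a\lesssim b\lesssim a$.

Let $A(z_1,z_2,z_3)$ be the area of the triangle with vertices $z_1,z_2,z_3$. The curvature of a non-atomic measure $\mu$ is
$$c^2(\mu)=\iiint\frac{16\,A(z_1,z_2,z_3)^2}{|z_1-z_2|^2|z_2-z_3|^2|z_3-z_1|^2}\,d\mu(z_1)\,d\mu(z_2)\,d\mu(z_3).$$
We say that $\mu$ has \emph{linear growth} if $\mu(B(z,r))\leq r$ for all $z\in\C$ and $r>0$. We also set
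$$\beta_\mu(x,r)^2=\inf_L\frac1{r^3}\int_{B(x,r)}\dist(y,L)^2\,d\mu(y),$$
the infimum being over all lines, and
$$J(\mu)=\int\!\!\int_0^\infty\beta_\mu(x,r)^2\,\frac{\mu(B(x,r))}{r}\,\frac{dr}r\,d\mu(x).$$

We will use three known theorems. The first is due to Melnikov and Tolsa.

\begin{thm}[\cite{Me}, \cite{T1}]\label{tolsa}
For every compact $E\subset\C$, $\gamma(E)$ is comparable to the supremum of $\mu(E)$ over the measures $\mu$ supported on $E$ with linear growth and $c^2(\mu)\leq\mu(E)$. Moreover, $\gamma$ is countably semiadditive.
\end{thm}

\begin{thm}[\cite{AT}]\label{at}
If $\mu$ is a compactly supported measure with linear growth, then $c^2(\mu)+\mu(\C)\approx J(\mu)+\mu(\C)$.
\end{thm}

The third is Tolsa's theorem on odd kernels \cite{T2}. The form below follows from the main lemma of Girela-Sarri\'on \cite{G} together with Theorem \ref{at}.

\begin{thm}[\cite{T2}, \cite{G}]\label{odd}
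Let $\mu$ be a compactly supported measure with linear growth. Let $K$ be an odd $C^2$ function on $\C$ with $|\nabla^jK(z)|\leq|z|^{-1-j}$ for $j=0,1,2$. Then
$$\int|K*\mu|^2\,d\mu\lesssim\mu(\C)+c^2(\mu).$$
\end{thm}

Our upper bound holds for a quantity smaller than Favard length.

\begin{df}
For a compact set $F\subset\C$ let
$$\Fav_*(F)=\left(\int_0^\pi|\pi_\theta(F)|^{-1/3}\,d\theta\right)^{-3}.$$
\end{df}
By H\"older's inequality, $\Fav_*(F)\leq\pi^{-4}\Fav(F)$.

We parametrize lines as $\ell=\pi_\theta^{-1}(p)$, with $\theta\in[0,\pi)$ and $p\in\R$, and we write $d\ell=dp\,d\theta$.

\begin{df}\label{crdef}
Let $\varphi:\{0,1,2,\dots\}\to[0,\infty)$ satisfy $\varphi(0)=0$. The \emph{$\varphi$-Crofton length} of a compact set $E$ is
$$\Cr_\varphi(E)=\lim_{\e\to0}\,\inf_U\int\varphi\big(\#(\ell\cap\partial U)\big)\,d\ell,$$
where $U\supset E$ runs over the finite unions of open discs of radii less than $\e$. For $\varphi(n)=n^\alpha$ we write $\Cr_\alpha$.
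\end{df}

\section{Projections of non-removable sets}\label{sec:upper}

\begin{thm}\label{main}
Let $E\subset\C$ be compact with $\diam(E)\leq1$ and $\gamma(E)>0$. Then
$$\int_0^{1/2}\frac{d\delta}{\delta\,\log^3(1/\delta)\,\Fav_*(E(\delta))^2}\lesssim\frac1{\gamma(E)^2}.$$
In particular the same estimate holds with $\Fav$ in place of $\Fav_*$.
\end{thm}

For $r>0$ consider the $\R^2$-valued kernel
$$K_r(z)=\frac{z}{|z|^2+r^2}.$$
Each coordinate of this kernel controls the mass that lies in the corresponding direction at scale $r$.

\begin{lm}\label{sym}
Let $\nu$ be a finite measure, $e$ a unit vector and $r>0$. Then
$$\int\left(\frac1{r^2}\int_{B(z,r)}|(z-w)\cdot e|\,d\nu(w)\right)^2d\nu(z)\leq60\int|e\cdot(K_r*\nu)|^2\,d\nu.$$
\end{lm}
\begin{proof}
Given $z_1,z_2,z_3$, let $a,b,c$ be the components along $e$ of $z_2-z_3$, $z_3-z_1$, $z_1-z_2$, and let $a',b',c'$ be their components along $ie$. Put $D_{lm}=|z_l-z_m|^2+r^2$. Expanding the square and symmetrizing, we get
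$$\int|e\cdot(K_r*\nu)|^2\,d\nu=\frac13\iiint\frac{-bc\,D_{23}-ca\,D_{31}-ab\,D_{12}}{D_{12}D_{23}D_{31}}\,d\nu\,d\nu\,d\nu.$$
Since $a+b+c=a'+b'+c'=0$, we have
\begin{align*}
-bc\,a^2-ca\,b^2-ab\,c^2&=0,\\
-bc\,a'^2-ca\,b'^2-ab\,c'^2&=(ab'-a'b)^2,\\
-bc-ca-ab&=\tfrac12(a^2+b^2+c^2).
\end{align*}
Hence the numerator equals
$$(ab'-a'b)^2+\tfrac12r^2(a^2+b^2+c^2)\geq r^2|b||c|.$$
Now restrict the integral to $z_2,z_3\in B(z_1,r)$, where $D_{12}D_{23}D_{31}\leq20r^6$.
\end{proof}

The next proposition provides one direction for each block of scales. It is the main part of the proof of Theorem \ref{main}.

\begin{pr}\label{block}
Let $\mu\neq0$ be a compactly supported measure with linear growth and $c^2(\mu)\leq\mu(\C)$. For $k\geq2$ there are Borel unit vector fields $e_k$ on $\C$ and numbers $\e_k\geq2^{-k/12}$, with $\sum_k\e_k^2\lesssim1$, such that the functions
$$b_j(z)=4^{j}\int_{B(z,2^{-j})}|(z-w)\cdot e_k(z)|\,d\mu(w),\qquad2^k\leq j<2^{k+1},$$
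satisfy
$$\int b_j^2\,d\mu\lesssim\e_k^2\,\mu(\C).$$
\end{pr}
\begin{proof}
We first find a flat scale above each block. For $R>0$ let
$$a(R)=R^{-6}\iiint_{\diam\{z_1,z_2,z_3\}\leq8R}A(z_1,z_2,z_3)^2\,d\mu\,d\mu\,d\mu.$$
Summing a geometric series for each triple, we obtain
$$\sum_{l\in\mathbb Z}a(2^{-l})\lesssim\iiint\frac{A(z_1,z_2,z_3)^2}{\diam\{z_1,z_2,z_3\}^6}\,d\mu\,d\mu\,d\mu\lesssim c^2(\mu)\leq\mu(\C).$$
Fix $k\geq2$. There is then an integer $l$ with $2^{k-1}\leq l<3\cdot2^{k-2}$ such that $R=2^{-l}$ satisfies
\begin{equation}\label{flat}
a(R)\lesssim2^{-k}\mu(\C).
\end{equation}
Put $\Lambda=2^{k/12}$ and $s_k=R/\Lambda$. Since $k/12\leq2^{k-2}$, we have
\begin{equation}\label{sk}
2^{-2^k}\leq s_k\leq2^{-2^{k-1}}.
\end{equation}

For each half-open dyadic square $Q$ of side $R$ choose a function $0\leq h_Q\leq1$, with Lipschitz constant $\lesssim1/R$, which equals $1$ on $3Q$ and vanishes off $5Q$. Let
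$$\nu_Q=h_Q\mu,\qquad m_Q=\nu_Q(\C),\qquad a_Q=R^{-6}\iiint A^2\,d\nu_Q\,d\nu_Q\,d\nu_Q.$$
Then
\begin{equation}\label{sums}
m_Q\lesssim R,\qquad\sum_Qm_Q\lesssim\mu(\C),\qquad\sum_Qa_Q\lesssim a(R).
\end{equation}
Consider the positive semidefinite matrix
$$S_Q=\iint(z-w)\otimes(z-w)\,d\nu_Q(z)\,d\nu_Q(w).$$
If $m_Q>0$ and $\Sigma$ is the covariance matrix of $\nu_Q/m_Q$, then $S_Q=2m_Q^2\Sigma$. The mean of $A^2$ over three independent points with law $\nu_Q/m_Q$ is $\frac32\det\Sigma$. Therefore $\det S_Q=\frac83m_QR^6a_Q$. Let $e_Q$ be a unit eigenvector for the smaller eigenvalue of $S_Q$. This eigenvalue is at most $(\det S_Q)^{1/2}$, that is,
$$\iint|(z-w)\cdot e_Q|^2\,d\nu_Q(z)\,d\nu_Q(w)\lesssim R^3(m_Qa_Q)^{1/2}.$$
We define $e_k(z)=e_Q$ for $z\in Q$. Since $|e_Q\cdot K_{s_k}(z)|\leq|z\cdot e_Q|/s_k^2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{top}
\int|e_Q\cdot(K_{s_k}*\nu_Q)|^2\,d\nu_Q\lesssim\frac{m_Q}{s_k^4}\,R^3(m_Qa_Q)^{1/2}\lesssim\Lambda^4(m_Qa_Q)^{1/2}.
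\end{equation}

Now let $2^k\leq j<2^{k+1}$ and $L_j=K_{2^{-j}}-K_{s_k}$. By (\ref{sk}), $2^{-j}\leq s_k$, and so
$$|z|\,|L_j(z)|\leq\frac{s_k^2}{|z|^2+s_k^2}.$$
By linear growth it follows that, for every $z$,
\begin{equation}\label{comm}
|L_j*\nu_Q(z)-h_Q(z)\,L_j*\mu(z)|\lesssim\frac1R\int\frac{s_k^2\,d\mu(w)}{|z-w|^2+s_k^2}\lesssim\frac1\Lambda.
\end{equation}
If $z\in Q$, then $B(z,2^{-j})\subset3Q$, where $\nu_Q$ and $\mu$ coincide. Hence Lemma \ref{sym}, (\ref{top}) and (\ref{comm}) yield
\begin{align*}
\int_Qb_j^2\,d\mu&\lesssim\int|e_Q\cdot(K_{2^{-j}}*\nu_Q)|^2\,d\nu_Q\\
&\lesssim\int_{5Q}|L_j*\mu|^2\,d\mu+\Lambda^{-2}m_Q+\Lambda^4(m_Qa_Q)^{1/2}.
\end{align*}
We sum over $Q$ using (\ref{flat}), (\ref{sums}) and the Cauchy--Schwarz inequality. Since $\Lambda^{-2}=\Lambda^42^{-k/2}=2^{-k/6}$, we get
$$\int b_j^2\,d\mu\lesssim\int|L_j*\mu|^2\,d\mu+2^{-k/6}\mu(\C).$$
Let $j_k$ be an index in $[2^k,2^{k+1})$ for which the right hand side is largest, and define $\e_k^2\,\mu(\C)$ to be that largest value.

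It remains to prove that
\begin{equation}\label{osc}
\sum_{k\geq2}\int|L_{j_k}*\mu|^2\,d\mu\lesssim\mu(\C).
\end{equation}
We have
$$L_{j_k}(z)=\int_{2^{-j_k}}^{s_k}\frac{2tz}{(|z|^2+t^2)^2}\,dt.$$
By (\ref{sk}), each $t>0$ belongs to at most three of these intervals of integration. The derivatives of order $p\leq2$ in $z$ of the integrand are $\lesssim t(|z|+t)^{-3-p}$. Thus every finite sum $T=\sum_k\pm L_{j_k}$ is smooth and odd, and
$$|\nabla^pT(z)|\lesssim\int_0^\infty\frac{t\,dt}{(|z|+t)^{3+p}}\lesssim|z|^{-1-p},\qquad p=0,1,2.$$
Theorem \ref{odd}, applied to each coordinate, gives $\int|T*\mu|^2\,d\mu\lesssim\mu(\C)$. Averaging over all choices of signs we obtain (\ref{osc}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{tolsa} there is a measure $\mu$ on $E$ with linear growth, $c^2(\mu)\leq\mu(E)$ and $\mu(E)\approx\gamma(E)$. Let $e_k,\e_k,b_j$ be given by Proposition \ref{block}, and let $P=\mu/\mu(E)$. Fix $n\geq0$, put $\delta=2^{-2^n}$, and for $z\in E$ define
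$$M(z,\theta)=\delta^{-1}\mu(\{w:|\pi_\theta(w-z)|\leq\delta\}).$$

Partition $\R$ into intervals $I$ of length $\delta$. If $\pi_\theta(z)\in I$, then $M(z,\theta)\geq\delta^{-1}\mu(\pi_\theta^{-1}I)$. Moreover, every $I$ with $\mu(\pi_\theta^{-1}I)>0$ lies in $\pi_\theta(E(\delta))$. Together with Jensen's inequality this gives
\begin{equation}\label{proj}
|\pi_\theta(E(\delta))|\geq\int\frac{d\mu(z)}{M(z,\theta)}\geq\mu(E)\left(\int M(z,\theta)^{1/3}\,dP(z)\right)^{-3}.
\end{equation}

We split $M$ according to the distance $|w-z|$. The points with $|w-z|\leq\delta$ contribute at most $1$. Let $M_*$ be the contribution of the points with $|w-z|>\max(\delta,2^{-4})$. For $2\leq k<n$ let $M_k$ be the contribution of the annuli
$$A_j(z)=\{w:2^{-j-1}<|w-z|\leq2^{-j}\},\qquad2^k\leq j<2^{k+1}.$$
Then $M\leq1+M_*+\sum_{2\leq k<n}M_k$.

If $|w-z|=d>\delta$, the set of $\theta$ with $|\pi_\theta(w-z)|\leq\delta$ has measure at most $\pi\delta/d$. In particular $\int_0^\pi M_*(z,\theta)\,d\theta\lesssim1$. For such $\theta$ the vector $(w-z)/d$ is within $2\delta/d$ of one of $\pm ie^{i\theta}$. Hence the weight
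$$\sigma_k(z,\theta)=|ie^{i\theta}\cdot e_k(z)|$$
is at most $|(w-z)\cdot e_k(z)|/d+2\delta/d$. Integrating over each annulus and using linear growth, we get
$$\int_0^\pi\sigma_k(z,\theta)M_k(z,\theta)\,d\theta\lesssim\sum_{2^k\leq j<2^{k+1}}\big(b_j(z)+2^j\delta\big)\leq1+\sum_{2^k\leq j<2^{k+1}}b_j(z).$$
Proposition \ref{block} gives $\int b_j\,dP\lesssim\e_k$, and $2^k\e_k\geq1$. Also $\int_0^\pi\sigma_k^{-1/2}\,d\theta$ is a finite absolute constant. Therefore, by H\"older's inequality,
$$\iint M_k^{1/3}\,d\theta\,dP\leq\left(\iint\sigma_kM_k\,d\theta\,dP\right)^{1/3}\left(\iint\sigma_k^{-1/2}\,d\theta\,dP\right)^{2/3}\lesssim(2^k\e_k)^{1/3}.$$
Since $t\mapsto t^{1/3}$ is subadditive, (\ref{proj}) now implies
$$\left(\frac{\mu(E)}{2^n\Fav_*(E(2^{-2^n}))}\right)^{1/3}\lesssim2^{-n/3}+\sum_{2\leq k<n}2^{(k-n)/3}\e_k^{1/3}.$$
The sequence $(\e_k^{1/3})$ has norm $\lesssim1$ in $\ell^6$. By Young's inequality, so does the right hand side as a sequence in $n$. Thus
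\begin{equation}\label{series}
\sum_{n\geq0}\frac1{4^n\Fav_*(E(2^{-2^n}))^2}\lesssim\frac1{\mu(E)^2}.
\end{equation}
Finally, $\Fav_*(E(\delta))$ is nondecreasing in $\delta$, and the integral of $\delta^{-1}\log^{-3}(1/\delta)$ over $[2^{-2^{n+1}},2^{-2^n}]$ is comparable to $4^{-n}$. The theorem follows from (\ref{series}).
\end{proof}

\begin{rem}
For every measurable $\Theta\subset[0,\pi)$ of positive measure we have $\Fav_*(F)\leq|\Theta|^{-3}\sup_{\theta\in\Theta}|\pi_\theta(F)|$. So to deduce removability it is enough to control the projections of $E(\delta)$ in a set of directions of fixed positive measure, which may depend on $\delta$.
\end{rem}

\section{Rotating Cantor sets and the integral test}\label{sec:cantor}
For a nondecreasing function $\psi:(0,1/2]\to(0,\infty)$ let
$$I(\psi)=\int_0^{1/2}\frac{d\delta}{\delta\,\log^3(1/\delta)\,\psi(\delta)^2}.$$

\begin{thm}\label{sharp}
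If $I(\psi)<\infty$, then there is a compact set $E\subset\C$ with $\gamma(E)>0$ such that, for all sufficiently small $\delta$,
$$|\pi_\theta(E(\delta))|\leq\psi(\delta)\quad\text{for every }\theta.$$
\end{thm}

We deduce this from a construction with two free sequences of parameters. The numbers $d_k$ are densities, and $m_k$ is the number of steps in a half turn.

\begin{pr}\label{constr}
Let $(m_k)_{k\geq0}$ be positive integers, and let $(d_k)_{k\geq0}$ be positive numbers with $\sum_kd_k^2<\infty$ and $1/2\leq d_{k+1}/d_k\leq2$. Put
$$p_k=2^{-2(m_0+\dots+m_k)-10k}.$$
Then there is a compact set $E$ with $\gamma(E)>0$ which, for every $k$, is covered by $1/p_k$ closed discs of a common radius $\delta_k$, with the following properties:
\begin{enumerate}
\item $p_k/(4d_k)\leq\delta_k\leq p_k/d_k$;
\item if $F_k$ is the union of the concentric closed discs of radius $2\delta_k$, then
$$|\pi_\theta(F_k)|\leq\frac{C_0}{d_km_k}\quad\text{for every }\theta,$$
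where $C_0$ is an absolute constant.
\end{enumerate}
\end{pr}
\begin{proof}
We build nested families of disjoint closed discs and give each disc a mass, which is shared equally among its children. The \emph{density} of a disc is its mass divided by its radius. We start from one disc of mass $1$ and radius $1/d_0$.

Stage $k$ begins with discs of a common radius $\rho_0$ and density $d_k$, which we call the discs of level $0$. Write $m=m_k$, and for $0\leq l<2m$ let
$$g_l=\tfrac14\big(m^{-1}+2^{l-2m}\big),\qquad\rho_{l+1}=\tfrac12(1-g_l)\rho_l.$$
A disc $B(a,\rho_l)$ of level $l$ has two children of level $l+1$, namely
$$B\big(a\pm(\rho_l-\rho_{l+1})e^{i\pi l/m},\ \rho_{l+1}\big).$$
They lie in $B(a,\rho_l)$, at distance $2g_l\rho_l$ from each other. We have $g_l\leq3/8$ and $\sum_{l<2m}g_l\leq3/4$, so $\prod_{l<2m}(1-g_l)\geq1/4$. Hence all the discs of levels $0,\dots,2m$ have density in $[d_k,4d_k]$.

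To end the stage, we give each disc of level $2m$ exactly $2^{10}$ children. Their centres form a concentric $32\times32$ square grid of spacing $\rho_{2m}/32$, and their radius is chosen so that their density is $d_{k+1}$. This radius lies between $2^{-11}\rho_{2m}$ and $2^{-7}\rho_{2m}$. So the children are contained in their parent, at mutual distances at least $\rho_{2m}/64$. They are the discs of level $0$ in stage $k+1$. We put $g_{2m}=1$.

Let $E$ be the limit set and $\mu$ the probability measure on $E$ which gives every disc its mass. The discs of level $2m$ in stage $k$ have mass $p_k$. We take them as the $k$-th cover, so that $\delta_k=\rho_{2m}$ and (1) holds.

\smallskip
\emph{The projections.} Let $Q=B(a,\rho_l)$ be a disc of level $l$ in stage $k$. The centre $a'$ of any disc of level $2m$ inside $Q$ has the form
\begin{equation}\label{centre}
a'=a+\sum_{j=0}^{2m-l-1}\pm t_je^{i\pi(l+j)/m},\qquad0<t_j\leq2^{-j}\rho_l,
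\end{equation}
and $\rho_{2m}\leq2^{l-2m}\rho_l$. Given $\theta$, choose $0\leq l<m$ such that $\pi l/m$ is within $\pi/m$ of $\theta+\pi/2$ modulo $\pi$. By (\ref{centre}), every $z\in B(a',2\rho_{2m})$ satisfies
$$|\pi_\theta(z-a)|\leq\sum_{j\geq0}2^{-j}\rho_l\,\frac{\pi(j+1)}m+2^{1-m}\rho_l\lesssim\frac{\rho_l}m.$$
The radii of the discs of level $l$ add up to at most $1/d_k$, and (2) follows.

\smallskip
\emph{The growth of $\mu$.} The radii of consecutive generations are comparable, and only boundedly many disjoint discs of radius comparable to $r$ can meet a given disc of radius $r$. Hence
\begin{equation}\label{growth}
\mu(B(y,r))\lesssim r\sup_kd_k\qquad\text{for all }y\in\C,\ r>0.
\end{equation}
Let $Q=B(a,\rho_l)$ again be a disc of level $l\leq2m$ in stage $k$. We claim that
\begin{equation}\label{local}
\mu(Q\cap B(y,r))\lesssim d_kr\qquad\text{for all }y\in\C,\ r\geq g_l\rho_l/64.
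\end{equation}
For $r\geq\rho_l$ this holds because $\mu(Q)\leq4d_k\rho_l$. For $r<\rho_l$, note that $g_l\rho_l\geq\rho_{2m}/4$. So some level of the same stage has radius comparable to $r$, and we count discs of that level as before.

\smallskip
\emph{The curvature of $\mu$.} By (\ref{centre}), if $l<2m$ and $z\in E\cap Q$, then
\begin{equation}\label{strip}
|\im(e^{-i\pi l/m}(z-a))|\leq\big(2\pi m^{-1}+2^{l-2m}\big)\rho_l\leq26\,g_l\rho_l.
\end{equation}
The final bound is trivially true for $l=2m$ as well.

For $x\in E$ and $r>0$ there is a smallest disc of the construction containing $E\cap B(x,r)$, because $E$ has no isolated points. Let $X(Q,r)$ be the set of $x\in E$ for which this disc is $Q$. If $x\in X(Q,r)$, then $x$ lies in one child of $Q$ and $B(x,r)$ meets another. We claim that
\begin{equation}\label{junction}
r\geq g_l\rho_l/64\qquad\text{and}\qquad|x-a|\leq64r.
\end{equation}
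For $l=2m$ this follows from the separation of the children. For $l<2m$ we have $r\geq2g_l\rho_l$. The function $\re(e^{-i\pi l/m}(z-a))$ has opposite signs on the two children, so its absolute value at $x$ is at most $r$. Together with (\ref{strip}) this proves (\ref{junction}).

By (\ref{local}), (\ref{strip}) and (\ref{junction}), for $x\in X(Q,r)$ we have
$$\frac{\mu(B(x,r))}r\lesssim d_k,\qquad\beta_\mu(x,r)^2\lesssim d_k\Big(\frac{g_l\rho_l}r\Big)^2,$$
and moreover $\mu(X(Q,r))\lesssim d_kr$. Therefore
\begin{align*}
\int_0^\infty\!\!\int_{X(Q,r)}\beta_\mu(x,r)^2\,\frac{\mu(B(x,r))}r\,d\mu(x)\,\frac{dr}r&\lesssim d_k^3\int_{g_l\rho_l/64}^\infty\Big(\frac{g_l\rho_l}r\Big)^2dr\\
&\lesssim d_k^2\,g_l\,\mu(Q).
\end{align*}
The discs of each level have total mass $1$, and $\sum_{l\leq2m}g_l\leq7/4$ in every stage. Summing over all discs we obtain
$$J(\mu)\lesssim\sum_kd_k^2<\infty.$$
By (\ref{growth}) and Theorem \ref{at}, $c^2(\mu)<\infty$. Since curvature is cubic in the measure, $t\mu$ is admissible in Theorem \ref{tolsa} for small $t>0$. Hence $\gamma(E)>0$.
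\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let
$$u_k=\frac1{2^k\psi(2^{-2^k})},\qquad k\geq0.$$
Since $\psi$ is nondecreasing, $\sum_ku_k^2\lesssim I(\psi)<\infty$. Put
$$m_k=2^k,\qquad d_k=256\,C_0\sum_{n\geq0}2^{-|k-n|}u_n.$$
Then $1/2\leq d_{k+1}/d_k\leq2$, and $\sum_kd_k^2<\infty$ by Young's inequality. Also $d_k\geq16\,C_0u_{k+4}$. Let $E$ be the set given by Proposition \ref{constr}.

We have $p_k\geq2^{-2^{k+2}-10k}$ and $(d_k)$ is bounded, so $\delta_k\geq2^{-2^{k+3}}$ for large $k$. For such $k$ and $2^{-2^{k+4}}\leq\delta\leq2^{-2^{k+3}}$ we get $E(\delta)\subset F_k$. Hence, for every $\theta$,
$$|\pi_\theta(E(\delta))|\leq\frac{C_0}{2^kd_k}\leq\frac1{2^{k+4}u_{k+4}}=\psi(2^{-2^{k+4}})\leq\psi(\delta).\qedhere$$
\end{proof}

Theorems \ref{main} and \ref{sharp} together give the integral test.

\begin{corollary}\label{test}
For a nondecreasing function $\psi:(0,1/2]\to(0,\infty)$ the following are equivalent:
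\begin{enumerate}
\item every compact set $E\subset\C$ with $\Fav(E(\delta))\leq\psi(\delta)$ for all small $\delta$ is removable for bounded analytic functions;
\item $I(\psi)=\infty$.
\end{enumerate}
\end{corollary}
\begin{proof}
If $I(\psi)<\infty$, apply Theorem \ref{sharp} to $\psi/\pi$. Suppose that $I(\psi)=\infty$ and that $E$ satisfies the bound in (1). By Theorem \ref{main}, every compact subset of $E$ of diameter at most $1$ has zero analytic capacity. By semiadditivity, $\gamma(E)=0$.
\end{proof}

\section{Crofton length of non-removable sets}\label{sec:crofton}
If $\varphi(n)\geq cn$ for all $n$ and some $c>0$, then Crofton's formula and Painlev\'e's estimate $\gamma(E)\leq\ha^1(\partial U)/2\pi$ give $c\,\gamma(E)\lesssim\Cr_\varphi(E)$. No sublinear $\varphi$ has this property. The same examples show that the hypothesis of finite length in David's theorem cannot be replaced by finiteness of $\ha^h$ for any gauge $h(r)=o(r)$.

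\begin{thm}\label{murai}
Let $\varphi$ be as in Definition \ref{crdef}, with $\varphi(n)/n\to0$ as $n\to\infty$. Let $h$ be a gauge function with $h(r)/r\to0$ as $r\to0$. Then there is a compact set $E\subset\C$ with $\gamma(E)>0$ such that
$$\Cr_\varphi(E)=0,\qquad\ha^h(E)=0,\qquad\text{and}\qquad|\pi_\theta(E)|=0\ \text{ for every }\theta.$$
\end{thm}
\begin{proof}
Let $d_k=1/(k+1)$. Choose constants $A_k\geq1$ such that
$$\varphi(n)\leq d_k^2\,n+A_k\qquad\text{for all }n\geq1.$$
Next choose integers $m_k\geq A_k/d_k^2$ so large that
$$h(2r)\leq d_k^2\,r\qquad\text{whenever }0<r\leq2^{-2m_k}/d_k.$$
Let $E$ be the set given by Proposition \ref{constr}. Then $\gamma(E)>0$, and $|\pi_\theta(E)|\leq C_0d_k$ for all $k$ and $\theta$, so all the projections of $E$ are null. Since $\delta_k\leq2^{-2m_k}/d_k$, the $k$-th cover satisfies
$$\frac{h(2\delta_k)}{p_k}\leq\frac{d_k^2\delta_k}{p_k}\leq d_k.$$
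Hence $\ha^h(E)=0$.

Let $U_k\supset E$ be the union of the open discs of radius $2\delta_k$ concentric with the discs of the $k$-th cover. Let $n_k(\ell)$ be the number of their closures which meet the line $\ell$. Then $\#(\ell\cap\partial U_k)\leq2n_k(\ell)$, and Proposition \ref{constr} gives
$$\int n_k(\ell)\,d\ell=\frac{4\pi\delta_k}{p_k}\leq\frac{4\pi}{d_k},\qquad\int_{\{n_k>0\}}d\ell=\Fav(F_k)\leq\frac{\pi C_0}{d_km_k}.$$
Since $\varphi(0)=0$, it follows that
$$\int\varphi\big(\#(\ell\cap\partial U_k)\big)\,d\ell\leq8\pi d_k+\frac{\pi C_0A_k}{d_km_k}\lesssim d_k.$$
Both $d_k$ and $\delta_k$ tend to $0$, and so $\Cr_\varphi(E)=0$.
\end{proof}

Taking $\varphi(n)=n/\log(2+n)$, which dominates every power $n^\alpha$ with $\alpha<1$ up to a constant, we obtain Murai's theorem in the full range, with a single set.

\begin{corollary}
There is a compact set $E\subset\C$ with $\gamma(E)>0$ and $\Cr_\alpha(E)=0$ for every $0<\alpha<1$.
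\end{corollary}

\end{document}
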